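\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\h}{\mathfrak h}
\newcommand{\e}{\mathbf e}
\newcommand{\q}{\mathbf q}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\T}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\sol}{\mathrm{sol}}
\newcommand{\rad}{\mathrm{rad}}
\newcommand{\sing}{\mathrm{sing}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\adj}{adj}

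\begin{document}
\title[Sine-Gordon equation in the energy space]{Soliton resolution for the sine-Gordon equation in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the long-time behavior of every finite-energy solution of
\[
f_{tt}-f_{xx}+\sin f=0,\qquad x\in\R,
\]
with no assumption of spatial decay, smallness or genericity. The solution is a superposition of kinks, breathers and their bound states, prescribed by the eigenvalues of the Lax pair, plus a remainder that tends to zero uniformly. In the energy norm, this remainder approaches a modified radiation field with explicit amplitude if and only if the transmission coefficient has no singular inner factor. This condition holds on a dense $G_\delta$ set, and we construct a solution for which it fails. We also show that multi-solitons are not asymptotically stable at the endpoint weight $s=1/2$.
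\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{General introduction}
We consider real solutions of the sine-Gordon equation
\begin{equation}\label{sg}
f_{tt}-f_{xx}+\sin f=0,\qquad (x,t)\in\R^2,
\end{equation}
with finite energy
\[
E=\int_\R\h\,dx,\qquad \h=\tfrac12(f_x^2+f_t^2)+1-\cos f .
\]
A pair $\vec f=(f,f_t)$ of finite energy will be called a \emph{state}. Its first component has limits in $2\pi\mathbb Z$ at $\pm\infty$. We identify $f$ with $f+2\pi$, and we normalize $f(-\infty)=0$ when states are added or subtracted. Distances are measured in $H^1\times L^2$. In this topology \eqref{sg} is globally well posed, $E$ is conserved, and smooth data give smooth solutions \cite{dLG}.

The equation has kinks and antikinks $\pm4\arctan e^x$, breathers
\[
4\arctan\Big(\frac{\beta\sin\alpha t}{\alpha\cosh\beta x}\Big),\qquad \alpha^2+\beta^2=1,
\]
and their Lorentz boosts. The soliton resolution conjecture predicts that a solution eventually splits into such waves and dispersive radiation. The natural setting for this question is the energy space, but there the usual inverse scattering analysis is not available. The reflection coefficient is only measurable, and eigenvalues may be multiple or accumulate on the real axis. Since a breather at rest has energy $16\beta$, even a small solution may contain infinitely many of them.

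\subsection{Main results and related literature}

\subsubsection{\bf Long-time asymptotics}
Cheng, Venakides and Zhou \cite{CVZ} treated soliton-free Schwartz data by the nonlinear steepest descent method of Deift and Zhou \cite{DZ}. The work closest to ours is that of Chen, Liu and Lu \cite{CLL}. They proved soliton resolution, with rates, for generic data in the weighted class $H^{2,s}_{\sin}\times H^{1,s}$, $s>\frac12$. Generic means that there are no spectral singularities and that the eigenvalues are finite in number, simple, and give distinct velocities.

There are recent results for other integrable equations. For the Benjamin--Ono equation, Gassot, G\'erard and Miller \cite{GGM} proved soliton resolution for decaying data, and Pan and Tian \cite{PT} lowered the weight to any exponent above $\frac12$. Badreddine, Killip and Vi\c{s}an \cite{BKV} found the limit of every $L^2$ solution on windows moving at constant speed. For the defocusing cubic NLS, which has no solitons, X.~Chen \cite{Ch} obtained a strong $L^2$ asymptotic formula for all $L^2$ data, with amplitude given by the transmission coefficient. He also showed that the usual formula with a fixed profile can fail. We know of no earlier description of all finite-energy solutions of \eqref{sg}.

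To state our results we need the conserved function $a$, the reciprocal of the transmission coefficient. In Section \ref{s:direct} we define it for every state and show that
\begin{equation}\label{afac}
a(z)=\prod_j\frac{z-z_j}{z-\bar z_j}\,\exp\Big(\frac i\pi\int_\R\frac{d\mu(s)}{s-z}\Big),\qquad z\in\C^+ .
\end{equation}
The $z_j\in\C^+$ are the \emph{eigenvalues}, repeated according to multiplicity. They are symmetric under $z\mapsto-\bar z$. The measure $\mu$ is positive and even, and $d\mu=-\log|a(s)|\,ds+d\mu_{\sing}$ with $\mu_{\sing}$ singular. The energy splits as $E=E_\sol+E_\rad+E_\sing$, where
\begin{gather*}
E_\sol=4\sum_j(1+|z_j|^{-2})\Im z_j,\qquad
E_\rad=-\frac2\pi\int(1+s^{-2})\log|a|\,ds,\\
E_\sing=\frac2\pi\int(1+s^{-2})\,d\mu_\sing .
\end{gather*}

A \emph{multi-soliton} is a state with simple eigenvalues and $\mu=0$. It is determined by its set $Z$ of eigenvalues and its norming constants $c:Z\to\C\setminus\{0\}$, and we denote it by $\vec W[Z,c]$ (Lemma \ref{l:multi}). It is \emph{finite} if $Z$ is finite, and then it is given by the classical explicit formulas. Put
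\[
k(z)=\tfrac14(z-z^{-1}),\qquad v(z)=\frac{1-|z|^2}{1+|z|^2}.
\]
The \emph{velocity} of $z\in Z$ is $v(z)$, and its \emph{center} is the point $x$ at which $|c(z)e^{2ik(z)x}|=1$. A \emph{bound state} is a multi-soliton whose eigenvalues all have the same velocity. Kinks, breathers and wobbling kinks are examples.

For $|v|<1$ set
\[
\gamma=\frac1{\sqrt{1-v^2}},\quad \rho(v)=\sqrt{\frac{1-v}{1+v}},\quad \kappa(v)=-\frac1\pi\log|a(\rho(v))|,\quad \A(v)=4\sqrt{\gamma\kappa}.
\]
Given a real phase $\Phi_t(v)$, define the \emph{radiation field}
\begin{equation}\label{rad}
\cR(x,t)=\frac{\A(v)}{\sqrt t}\Re\Big[e^{i(\tau+\Phi_t(v))}(1,-iv\gamma,i\gamma)\Big],\qquad v=\frac xt,\quad\tau=\sqrt{t^2-x^2},
\end{equation}
for $|x|<t$, and $\cR=0$ otherwise. To leading order, its components are the wave $t^{-1/2}\A\cos(\tau+\Phi_t)$ and the $x$ and $t$ derivatives of that wave.

\begin{theorem}[Soliton resolution]\label{t:main}
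Let $f$ be any finite-energy solution of \eqref{sg}. For each $t\ge1$ there are finite bound states $\vec W_{1,t},\dots,\vec W_{K(t),t}$ and a phase $\Phi_t$ such that, with
\[
\vec f(t)=\sum_{j=1}^{K(t)}\vec W_{j,t}+(f_r,g_r),
\]
the following statements hold as $t\to\infty$.
\begin{enumerate}
\item Every eigenvalue of a $\vec W_{j,t}$ is an eigenvalue of $f$. An eigenvalue $z$ of multiplicity $n$ belongs to at most $n$ of the $\vec W_{j,t}$, and to exactly $n$ of them for large $t$. Its $n$ centers are $v(z)t+o(t)$, and their mutual distances tend to infinity.
\item $\|f_r\|_{L^\infty}+\sup_y\|(f_r,g_r)\|_{H^1\times L^2(y,y+1)}\to0$.
\item $\frac12\|(f_r,\partial_xf_r,g_r)-\cR(\cdot,t)\|_{L^2}^2\to E_\sing$.
\item The phase $\Phi_t$ is constant on the intervals $L(t)t^{-1/2}[j,j+1)$, $j\in\mathbb Z$, for some $L(t)\to\infty$. For every $\lambda>1$,
\[
e^{i\Phi_{\lambda t}}-\lambda^{-i\kappa}e^{i\Phi_t}\to0\quad\text{in measure on }\{\kappa>0\}.
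\]
\end{enumerate}
\end{theorem}

The number $K(t)$ may tend to infinity. If no two eigenvalues, other than the pairs $z,-\bar z$, have the same modulus, then each $\vec W_{j,t}$ is a single kink, antikink or breather. Statement (4) is the logarithmic phase correction $-\kappa\log t$ of modified scattering. Under a mild condition the solitons need no modulation.

\begin{theorem}[Asymptotic parameters]\label{t:exact}
For $\rho>0$ let $Z_\rho$ be the set of eigenvalues of modulus $\rho$. Let $a_>$ and $a_<$ be obtained from \eqref{afac} by keeping only the eigenvalues and the part of $\mu$ in $|z|>\rho$ and in $|z|<\rho$, respectively. Suppose that the eigenvalues in $Z_\rho$ are simple and that $\mu(\{\rho\})=0$. Let $c$ denote the norming constants of $\vec f(0)$, and let $W_\rho$ be the solution with data $\vec W[Z_\rho,c\,a_</a_>]$. Then, modulo $2\pi$,
\[
(\vec f-\vec W_\rho)(\cdot+v(\rho)t,t)\to0\quad\text{in }H^1_\loc\times L^2_\loc .
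\]
If the eigenvalues have finitely many moduli and the hypothesis holds for each of them, then statements (2)--(4) of Theorem \ref{t:main} hold with the $\vec W_\rho(t)$ in place of the $\vec W_{j,t}$.
\end{theorem}

By (3), the error in the decomposition into solitons and radiation tends to zero in the energy norm exactly when $E_\sing=0$. This is typical, but it does not always happen.

\begin{theorem}[The singular part]\label{t:sing}
The states with $E_\sing=0$ form a dense $G_\delta$ subset of the energy space. On the other hand, there is a state with
\[
a(z)=\exp\Big(-\frac{i\sigma}{z-1}-\frac{i\sigma}{z+1}\Big),\qquad\sigma>0 .
\]
The corresponding solution tends to zero uniformly, while $\int_{|x|>\eps t}\h\,dx\to0$ for every $\eps>0$.
\end{theorem}

This solution has positive energy and contains no soliton. It is not asymptotic in the energy norm to any field bounded by $t^{-1/2}g(x/t)$ with $g\in L^2$. So the resolution conjecture, with the remainder measured in the energy norm, is false for general finite-energy data.

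\begin{remark}
Theorem \ref{t:main} gives no rate, and it determines $\Phi_t$ only through (4). For the generic weighted data of \cite{CLL}, that paper gives both a rate and an explicit phase. In view of \cite{Ch} we do not expect a fixed-profile formula in the energy space, but we do not prove that it fails.
\end{remark}

\subsubsection{\bf Stability of solitons}
Asymptotic stability of the kink under weighted perturbations is proved in \cite{CLL,KY,LS,CL}, and a result for a restricted class of finite-energy perturbations is in \cite{AMP}. Write $H^{n,s}$ for the Sobolev space with weight $\langle x\rangle^s$, and $L^{2,s}=H^{0,s}$. In \cite{CLL}, multi-solitons are shown to be asymptotically stable on moving windows under perturbations in $H^{1,s}\times L^{2,s}$ for $s>\frac12$. Counterexamples are given there for $s<\frac12$, and the case $s=\frac12$ is left open.

\begin{corollary}\label{c:stab}
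Let $\vec W$ be zero or a finite multi-soliton.
\begin{enumerate}
\item Let $s>\frac12$ and let $\vec f(0)-\vec W$ be small in $H^{1,s}\times L^{2,s}$. Then the eigenvalues of $f$ are simple, close to those of $\vec W$, and equal to them in number. Moreover $f$ is the sum of the solutions $W_\rho$, the radiation \eqref{rad}, and an error that tends to zero in the energy norm.
\item For all $n\in\mathbb N$ and $\eps>0$ there is $g\in C_c^\infty$ with $\|g\|_{H^{n,1/2}}<\eps$ such that $\vec W+(0,g)$ has an eigenvalue within $\eps$ of $z=1$. For small $\eps$ the solution therefore carries an additional breather, and asymptotic stability fails at $s=\frac12$.
\end{enumerate}
\end{corollary}

\subsection{Some discussions}
We solve no Riemann--Hilbert problem for $f$. The Jost functions of any state are bounded by $1$ on $\C^+$, so they have weak limits under translation and rescaling, and we classify these limits. Classifying limits of translates is the strategy of Martel and Merle \cite{MM}, and the conclusion that they are reflectionless is in the spirit of Remling's theorem \cite{Re}. For the Zakharov--Shabat system with $L^2$ potentials, trace formulas with a possibly singular measure appear in Koch and Tataru \cite{KT}. The bound on the Jost functions is familiar from the $SU(2)$ nonlinear Fourier transform \cite{AMT}.

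The main difficulty is an atom of $\mu$ or a multiple eigenvalue at exactly the observer's velocity, where the phase gives no decay. We handle it by differentiating in the spectral parameter, which produces a factor $t$. This step was suggested by Shkarin's argument \cite{Sh} for operators commuting with the Volterra operator.

For the radiation we rescale at Lebesgue points of the scattering data. The limit is the parabolic cylinder model of \cite{DZ}, which gives the Zakharov--Manakov amplitude \cite{ZM}. We define the phase by averaging over windows of length about $\sqrt t$, as in the wave packet method of Ifrim and Tataru \cite{IT}.

The example in Theorem \ref{t:sing} is a sine-Gordon analogue of the rogue waves of infinite order of Bilman, Ling and Miller \cite{BLM}, whose anomalous decay is studied in \cite{BM}. Corollary \ref{c:stab}(2) rests on the $L^1$ threshold for eigenvalues of Klaus and Shaw \cite{KS}.

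\subsection{Notations}
We write $\sigma_1,\sigma_3$ for the Pauli matrices, $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$, and $\e_1,\e_2$ for the standard basis. For $u\in\C^2$ let $\tilde u=(\bar u_2,-\bar u_1)^T$ and $u^\perp=(u_2,-u_1)$. Norms of vectors and tensors are Euclidean. We set $\partial_\pm=\partial_t\pm\partial_x$ and
\begin{gather*}
\theta(z;x,t)=\tfrac14\big((t+x)z+(t-x)z^{-1}\big),\qquad w=f_x+f_t,\\
\h_\pm=\tfrac12(f_t\pm f_x)^2+1-\cos f,\qquad \mathbf f=(\sin f,f_x,f_t).
\end{gather*}
Thus $2\h=\h_++\h_-=|\mathbf f|^2+(1-\cos f)^2$. Since $|\partial_x\cos f|\le\h$,
\begin{equation}\label{sob}
\sup_{\mathcal I}(1-\cos f)\le2\int_{\mathcal I}\h\,dx\quad\text{for every interval $\mathcal I$ with }|\mathcal I|\ge1 .
\end{equation}

\subsection{Organization of the paper}
Sections \ref{s:direct} and \ref{s:weak} develop direct scattering for states and its behavior under weak limits. Section \ref{s:rays} classifies the long-time limits of translates, and Section \ref{s:rad} constructs the radiation. Theorems \ref{t:main} and \ref{t:exact} are proved in Section \ref{s:res}, and the remaining results in Section \ref{s:stab}.

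\section{Direct scattering in the energy space}\label{s:direct}

\subsection{Jost functions}
Let $Q=e^{fJ}\sigma_3=\cos f\,\sigma_3+\sin f\,\sigma_1$. In the gauge of \cite{CLL}, equation \eqref{sg} is the compatibility condition of
\begin{equation}\label{lax}
\partial_+\psi=\Big(-\frac{iz}2\sigma_3+\frac w2J\Big)\psi,\qquad\partial_-\psi=-\frac i{2z}Q\psi .
\end{equation}
In particular $\psi_x=A\psi$, where
\[
A=-ik\sigma_3+U,\qquad U=\frac i{4z}(Q-\sigma_3)+\frac w4J .
\]
We have $|U|\lesssim(1+|z|^{-1})\h^{1/2}$, and the diagonal of $U$ is integrable.

\begin{lemma}\label{l:jost}
For every state and $z\in\C^+$, the equations $\partial_xm^\mp=(A\pm ik)m^\mp$ have unique solutions with $m^-(-\infty)=\e_1$ and $m^+(+\infty)=\e_2$. They are holomorphic in $z$, and $a=\det(m^-,m^+)$ does not depend on $x$. The following statements hold, as do their analogues for $m^+$.
\begin{enumerate}
\item $0<|m^-|\le1$, and every solution of the same equation that is bounded near $-\infty$ is a multiple of $m^-$.
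\item Locally uniformly in $z$, we have $m^-(-\infty)=\e_1$, $m^-(+\infty)=a\e_1$, and
\[
|m_2^-(x)|\lesssim\int_{-\infty}^xe^{-2(x-y)\Im k}\,\h(y)^{1/2}dy .
\]
\item $|m^-(x,iy)-\e_1|\le C(E)y^{-1/2}$ for $y\ge1$, and $4y(1-m_1^-(x,iy))\to\int_{-\infty}^x\h_+$ as $y\to\infty$, for all $x\le+\infty$.
\item For two states, the difference of the $m^-(x)$ is at most the $L^1(-\infty,x)$ norm of the difference of the $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider
\begin{equation}\label{volt}
m_1(x)=1+\int_{-\infty}^x(Um)_1\,dy,\qquad m_2(x)=\int_{-\infty}^xe^{2ik(x-y)}(Um)_2\,dy .
\end{equation}
For $x_0$ very negative this is a contraction in $L^\infty\times L^2(-\infty,x_0)$, locally uniformly in $z$. This gives existence and holomorphy. The matrix $A+A^*=\frac12(\sigma_3+|z|^{-2}Q)\Im z$ has operator norm at most $2\Im k$. So the equation for $m^-$ is contractive forward in $x$, which gives the bound in (1), and (4) by Duhamel's formula. If $m$ is another solution bounded near $-\infty$, then the constant $e^{-2ikx}\det(m^-,m)$ tends to zero there. This proves (1) and uniqueness.

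The estimate in (2) follows from \eqref{volt}. Hence $m_2\in L^2(\R)$, $m_2(+\infty)=0$, and $m_1(+\infty)$ exists. It equals $a$ because $m^+(+\infty)=\e_2$.

For $z=iy$ we have $2ik=-\frac12(y+y^{-1})$. Then \eqref{volt} gives $\|m_2\|_2\lesssim y^{-1}$, $\|m_2\|_\infty\lesssim y^{-1/2}$ and $\|m_1-1\|_\infty\lesssim y^{-1}$, with constants depending on $E$. So $(Um)_2\to w/4$ and $ym_2\to w/2$ in $L^2$. Therefore $4y(Um)_1\to\cos f-1-\frac12w^2$ in $L^1$, which proves (3).
\end{proof}

There are two symmetries. First, $m^\pm(-\bar z)=\overline{m^\pm(z)}$. Second, if $\psi$ solves $\psi_x=A\psi$ at $z$, then $e^{-fJ/2}\psi$ solves the equation of the state $(-f,f_t)$ at $-1/z$, and $k(-1/z)=k(z)$. So, up to sign, the Jost functions and the function $a$ of $(-f,f_t)$ at $-1/z$ are
\begin{equation}\label{sym}
e^{-fJ/2}m^\pm(z)\quad\text{and}\quad a(z).
\end{equation}
This symmetry exchanges $\h_+$ and $\h_-$.

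\begin{lemma}\label{l:bdry}
For compact $\mathcal K\subset\R\setminus\{0\}$ we have $\int_{\mathcal K}-\log|m^\pm(x,s+i\eps)|\,ds\to0$ as $\eps\downarrow0$. In particular $|m^\pm(x,s)|=1$ for almost every real $s$.
\end{lemma}

\begin{proof}
The function $u_x=-\log|m^-(x,\cdot)|$ is nonnegative and superharmonic, so $\int u_x(s+i\eps)(1+s^2)^{-1}ds\le\pi u_x(i+i\eps)$. The matrix that carries $m^-(x')$ to $m^-(x)$ is holomorphic near $\mathcal K$ and unitary on $\mathcal K$. Hence $u_x-u_{x'}=O(\eps)$ on $\mathcal K+i\eps$, and the upper limit of the integral is at most $C_{\mathcal K}u_{x'}(i)$. Let $x'\to-\infty$. The proof for $m^+$ is the same.
\end{proof}

\subsection{The trace formula}
Let $h\not\equiv0$ be holomorphic on $\C^+$ with $|h|\le1$ and zeros $z_j$. The canonical factorization \cite[Ch.~II]{Ga} states that
\[
-\log|h(z)|=\sum_j\log\Big|\frac{z-\bar z_j}{z-z_j}\Big|+\frac1\pi\int\frac{\Im z}{|z-s|^2}\,d\mu_h(s)+c\Im z ,
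\]
where $c\ge0$ and $\mu_h$ is the vague limit of $-\log|h(s+i\eps)|\,ds$. The absolutely continuous part of $\mu_h$ is $-\log|h(s)|\,ds$. Put
\[
\M(h)=\frac1\pi\sup_{y>0}\int-\log|h(s+iy)|\,ds .
\]
Then $\M(h)=2\sum\Im z_j+\mu_h(\R)/\pi$ if $c=0$, and $\M(h)=\infty$ otherwise. So $\M$ is additive under products. By Fatou's lemma it is lower semicontinuous under locally uniform convergence. If $-y\log|h(iy)|$ has a finite limit as $y\to\infty$, then $\M(h)$ is finite by Fatou's lemma, and it equals that limit by dominated convergence.

Put $\|\nu_h\|=2\M(h)+2\M(h(-1/\cdot))$. When this number is finite, it is the total mass of the measure
\[
\nu_h=4\sum_j(1+|z_j|^{-2})\Im z_j\,\delta_{z_j}+\frac2\pi(1+s^{-2})\mu_h
\]
on $\overline{\C^+}\setminus\{0\}$. If moreover $h(i\infty)=1$, then $h$ is given by the product in \eqref{afac}, and so is determined by $\nu_h$. Lemma \ref{l:jost}(3) and \eqref{sym} now give
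\begin{equation}\label{trace}
4\M(m_1^-(x,\cdot))=\int_{-\infty}^x\h_+,\qquad4\M(m_2^+(x,\cdot))=\int_x^\infty\h_+,\qquad\|\nu_a\|=E .
\end{equation}
This proves \eqref{afac} and the splitting of $E$. In particular, $a=1$ only for the zero state.

\subsection{Time evolution}
For a smooth solution $f$, let $\T(x,t;z)$ be the matrix solution of \eqref{lax} with $\T(0,0;z)=I$. It is holomorphic in $z\ne0$ and lies in $SU(2)$ for real $z$. It can be computed from $\T_x=A\T$ at $t=0$, followed by the second equation in \eqref{lax}, which involves no derivative of $f$. So $\T$ converges locally uniformly when the data converge in the energy space. This defines $\T$, with the same properties, for every finite-energy solution.

The function $m=e^{i\theta}\T m^-(0,0)$ solves the equation for $m^-$ at each time, and $\partial_-m=\frac i{2z}(I-Q)m$. As $x\to-\infty$ we have $Q\to\sigma_3$, uniformly for bounded $t$. Since $(I-\sigma_3)\e_1=0$, it follows that $m(x,t)\to\e_1$. The same argument applies to $m^+$. Hence
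\begin{equation}\label{evol}
\Psi(x,t)=(\psi^-,\psi^+):=(e^{-i\theta}m^-,e^{i\theta}m^+)\quad\text{satisfies}\quad\Psi(x,t)=\T(x,t)\Psi(0,0).
\end{equation}
Thus $a$ is conserved. At an eigenvalue $z$,
\begin{equation}\label{norming}
m^-(x,t,z)=c(z)e^{2i\theta(z;x,t)}m^+(x,t,z),
\end{equation}
where $c(z)\ne0$ is by definition the norming constant of $\vec f(0)$. For almost every real $z$ the $\psi^\pm$ are unit vectors and $b=(\psi^+)^*\psi^-$ does not depend on $(x,t)$. So $|a|^2+|b|^2=1$ and
\begin{equation}\label{jump}
m^-=be^{2i\theta}m^++a\,\widetilde{m^+},\qquad m^+=\bar be^{-2i\theta}m^--a\,\widetilde{m^-}.
\end{equation}

\section{Weak limits and multi-solitons}\label{s:weak}

We use two standard facts. A bounded sequence in $H^\infty(\C^+)$ that converges pointwise has weak-$*$ convergent boundary values. A bounded holomorphic $2\times2$ matrix function on $\C^+$ with determinant $1$ and unitary boundary values is constant, because both it and its inverse are contractions.

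\begin{lemma}\label{l:weak}
Let $\vec f_n$ be states of bounded energy. Along a subsequence, $\vec f_n$ converges weakly in $H^1_\loc\times L^2_\loc$, modulo $2\pi$, to a state $\vec W$. Moreover, locally uniformly,
\[
m_n^\pm\to\alpha^\pm m_W^\pm,\qquad a_n\to a:=\alpha^-a_W\alpha^+ ,
\]
where $\alpha^\pm(z)$ are holomorphic, $|\alpha^\pm|\le1$ and $\alpha^\pm(i\infty)=1$. We have $\|\nu_a\|\le\liminf E(\vec f_n)$. If $E(\vec f_n)\to\|\nu_a\|$, then for all $x$
\begin{equation}\label{half}
\int_{-\infty}^x\h(\vec f_n)\to\|\nu_{\alpha^-}\|+\int_{-\infty}^x\h(\vec W),
\end{equation}
and $\vec f_n\to\vec W$ strongly in $H^1_\loc\times L^2_\loc$.
\end{lemma}

\begin{proof}
Extract a weak limit, and use Montel's theorem for $m_n^\pm(0,\cdot)$. The coefficients $A_n$ converge weakly in $L^2_\loc$. So the $m_n^\pm$ converge locally uniformly to solutions of the equations of $\vec W$ that are bounded by $1$. By Lemma \ref{l:jost}(1) these are multiples $\alpha^\pm m_W^\pm$. Letting $x\to\pm\infty$ gives $|\alpha^\pm|\le1$, and Lemma \ref{l:jost}(3) gives the value at $i\infty$.

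By \eqref{trace} and lower semicontinuity,
\[
\liminf\int_{-\infty}^x\h_+(\vec f_n)\ge4\M(\alpha^-)+\int_{-\infty}^x\h_+(\vec W).
\]
By \eqref{sym} the same holds for $\h_-$, with $\alpha^-(-1/\cdot)$ in place of $\alpha^-$. Averaging the two gives \eqref{half} as a lower bound. The analogous lower bound holds on $(x,\infty)$ with $\alpha^+$, and the two right sides add up to $\|\nu_a\|$. If $E(\vec f_n)\to\|\nu_a\|$, both bounds must therefore be limits. Convergence of the local energies turns weak convergence into strong convergence.
\end{proof}

Let $Z\subset\C^+$ be invariant under $z\mapsto-\bar z$, with $\sum_Z(1+|z|^{-2})\Im z<\infty$. Let $c:Z\to\C\setminus\{0\}$ satisfy $c(-\bar z)=\overline{c(z)}$, and put $B_Z(z)=\prod_{\zeta\in Z}(z-\zeta)/(z-\bar\zeta)$. For finite $Z$ it is classical that there is an explicit state with $a=B_Z$ and norming constants $c$, and that it approaches its limits exponentially \cite[Part II, Ch.~II]{FT}.

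\begin{lemma}\label{l:multi}
For all such $Z$ and $c$ there is exactly one state $\vec W[Z,c]$ with $a=B_Z$ and norming constants $c$. If $Z_n\subset Z$ increase to $Z$ and $c_n\to c$ pointwise, then $\vec W[Z_n,c_n]\to\vec W[Z,c]$ in the energy space.
\end{lemma}

\begin{proof}
Fix $x$. The matrix $M=(m^-,m^+)$ of such a state has the following properties:
\begin{itemize}
\item it is bounded and holomorphic on $\C^+$, with $\det M=B_Z$ and $M(i\infty)=I$;
\item its boundary values are unitary, by Lemma \ref{l:bdry};
\item $M(z)(1,-c(z)e^{2ikx})^T=0$ for $z\in Z$.
\end{itemize}
If $M'$ also has these properties, then $M'\adj M$ vanishes on $Z$. So $M'M^{-1}$ is bounded, hence constant, hence equal to $I$. Since $M$ determines $A$, the state is unique.

Apply Lemma \ref{l:weak} to $\vec W[Z_n,c_n]$. Then $\alpha^-a_W\alpha^+=B_Z$, and $\alpha^-m_W^-=c\,\alpha^+m_W^+$ at $x=0$ and $z\in Z$. If one of $\alpha^\pm(z)$ vanished, both would, and $z$ would be a double zero of $B_Z$. So $\alpha^\pm=1$, and $\vec W$ has the required data. The energies converge to $E(\vec W)$, so by \eqref{half} no energy escapes to infinity and the convergence is global. Taking the $Z_n$ finite first gives existence in general.
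\end{proof}

\section{Long-time limits along rays}\label{s:rays}

From now on $f$ is a fixed finite-energy solution. Put $\rho(v)=0$ for $v\ge1$ and $\rho(v)=\infty$ for $v\le-1$.

\begin{proposition}\label{p:rigid}
Let $t_n\to\infty$ and $x_n/t_n\to v\in[-\infty,\infty]$, and put $\rho=\rho(v)$. Let $\vec W$ and $\alpha^\pm$ be given by Lemma \ref{l:weak} for $\vec f(\cdot+x_n,t_n)$. Then the convergence to $\vec W$ is locally strong, and:
\begin{enumerate}
\item $\nu_{\alpha^+a_W}$ vanishes on $|z|>\rho$, and $\nu_{\alpha^-a_W}$ vanishes on $|z|<\rho$;
\item $\vec W$ is zero or a bound state of velocity $v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Strong convergence holds because $a$ and $E=\|\nu_a\|$ do not depend on $n$. A subscript $n$ will denote evaluation at $(x_n,t_n)$, and a subscript $0$ evaluation at $(0,0)$. The functions $m_W^\pm$ are taken at $x=0$. By \eqref{evol} we have $\Psi_n\adj\Psi_0=a\T_n$, that is,
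\begin{equation}\label{key}
F_n-e^{2i\theta_n}H_n=aY_n,
\end{equation}
where
\[
F_n=m_n^-(m_0^+)^\perp,\qquad H_n=m_n^+(m_0^-)^\perp,\qquad Y_n=e^{i\theta_n}\T_n .
\]
Here $|F_n|,|H_n|\le1$. The matrix $Y_n$ is holomorphic in $\C\setminus\{0\}$ and unitary on the real axis.

\emph{Step 1: the region $|z|>\rho$.} For almost every $r$, the function $a$ has nonzero nontangential limits at $\pm r$ and no zero of modulus $r$. It is then bounded below on the upper semicircle of radius $r$. Take two such radii $\rho<r_1<r_2$, and let $\Omega=\{z\in\C^+:r_1<|z|<r_2\}$. In the formula
\[
\Im\theta_n=\tfrac14\big[(t_n+x_n)-(t_n-x_n)|z|^{-2}\big]\Im z
\]
the bracket tends to $+\infty$ uniformly on $\overline\Omega$. By \eqref{key}, $Y_n$ is bounded on $\partial\Omega$ uniformly in $n$, hence also in $\Omega$. Letting $n\to\infty$ in \eqref{key} gives $|\alpha^-||m_W^-||m_0^+|\le C|a|$, that is,
\[
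|m_W^-||m_0^+|\le C|\alpha^+a_W|\quad\text{in }\Omega .
\]
So $\alpha^+a_W$ has no zero in $\Omega$. By Lemma \ref{l:bdry}, the measure $\mu_{\alpha^+a_W}$ is absolutely continuous on $r_1<|s|<r_2$.

Next, $e^{2i\theta_n}m_n^+$ is bounded and tends to zero pointwise in $\Omega$. By Green's formula its boundary values on $r_1<|s|<r_2$ tend to zero weak-$*$. The first identity in \eqref{jump} then gives $\alpha^-m_W^-=a\,\overline{\alpha^+}\,\widetilde{m_W^+}$ almost everywhere on this set. Hence $|\alpha^-|\le|a|=|\alpha^-||\alpha^+a_W|$, so $|\alpha^+a_W|=1$ there. This proves the first half of (1).

For $|z|<\rho$, multiply \eqref{key} by $e^{-2i\theta_n}$, use the second identity in \eqref{jump}, and argue in the same way. This proves (1). So $\nu_{a_W}$ is carried by $|z|=\rho$. If $|v|\ge1$, then $\vec W=0$ by \eqref{trace}. For $|v|<1$ it remains to exclude multiple zeros of $a_W$ and atoms at $\pm\rho$.

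\emph{Step 2: multiple zeros.} Let a prime denote $\partial_z$, and put $D_n=H_n'+2i\theta_n'H_n$. From \eqref{key} and its derivative,
\begin{equation}\label{virial}
\Xi_n:=F_n'\otimes H_n-D_n\otimes F_n=(aY_n)'\otimes H_n-D_n\otimes aY_n .
\end{equation}
By Cauchy's estimates, $F_n'$ and $H_n'$ are bounded by $1/\Im z$. So $\Xi_n/t_n$ converges locally uniformly in $\C^+$ to a function $\Xi$ with
\[
|\Xi|=\frac{1+v}2\,\frac{|z^2-\rho^2|}{|z|^2}\,\Big|\frac a{a_W}\Big|\,\mathcal N,\qquad\mathcal N=|m_W^-||m_W^+||m_0^-||m_0^+|>0 .
\]
At a zero of $a$ of order $d$, the right side of \eqref{virial} vanishes to order at least $d-1$. So do $\Xi$ and $a/a_W$. Hence the zeros of $a_W$ are simple.

\emph{Step 3: atoms.} Write $a=Sa_1$, where $S=\exp(-i\sigma/(z-\rho))$ and $\sigma=\mu(\{\rho\})/\pi$. Then $|a_1|\le1$ and $\mu_{a_1}(\{\rho\})=0$. Let $S_W$ be the corresponding factor of $a_W$. Let $\Delta$ be the disc $|z-\rho-i|<1$. In $\Delta$ we have $2\Im z\ge|z-\rho|^2$, and on $\partial\Delta\setminus\{\rho\}$ we have $|S|=e^{-\sigma/2}$. Consider
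\[
g_n=\frac{(z-\rho)^2\,\Xi_n}{t_nS}.
\]
By the first expression in \eqref{virial}, $g_n$ is bounded on $\partial\Delta\setminus\{\rho\}$ uniformly in $n$. In $\Delta$ we have $|a|\le|S|$ and $|a'|\lesssim|z-\rho|^{-2}|S|$. So the second expression shows that each $g_n$ is bounded in $\Delta$. By the maximum principle, the bound in $\Delta$ is uniform in $n$. Letting $n\to\infty$ gives
\[
|z-\rho|^3|a_1|\,\mathcal N\le C|a_W|\le C|S_W|\quad\text{in }\Delta .
\]
Outside $\Delta$ the function $|S_W|$ is bounded below. So $|z-\rho|^3|a_1|\mathcal N\le C|S_W|$ at all points of $\C^+$ near $\rho$. Take logarithms, integrate over $z=s+i\eps$ with $|s-\rho|<\delta$, and let $\eps\downarrow0$. By Lemma \ref{l:bdry},
\[
\mu_{a_W}(\{\rho\})\le\mu_{a_1}([\rho-\delta,\rho+\delta])+O(\delta|\log\delta|).
\]
The right side tends to zero with $\delta$. By symmetry there is no atom at $-\rho$ either.
\end{proof}

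\begin{corollary}\label{c:dist}
For every bounded continuous function $\chi$,
\[
\int\chi(x/t)\,\h(x,t)\,dx\to\int\chi(v(z))\,d\nu_a(z)\qquad(t\to\infty).
\]
The part $E_\rad$ of $\nu_a$ contributes $\frac12\int\chi\gamma^2\A^2dv$ to the right side.
\end{corollary}

\begin{proof}
Take $x_n=vt_n$, where $\nu_a$ gives no mass to $|z|=\rho(v)$. By Proposition \ref{p:rigid}, $\vec W=0$ and $\nu_{\alpha^-}$ is the restriction of $\nu_a$ to $|z|>\rho(v)$. So \eqref{half} gives convergence of the distribution functions. The last assertion follows from $(1+\rho^{-2})|d\rho|=2\gamma^3dv$.
\end{proof}

\section{Radiation inside the light cone}\label{s:rad}

\subsection{The local model}
Call $v\in(-1,1)$ \emph{regular} if $\rho=\rho(v)$ is a Lebesgue point of $a$ and $b$ at which $a\ne0$ and $|a|^2+|b|^2=1$. Almost every $v$ is regular. Fix such a $v$ and a sequence $t_n\to\infty$, and put
\[
\ell=\sqrt{2t_n/\gamma^3},\qquad\vartheta=\theta(\rho;x,t),\qquad q_n=\frac\ell4\big(w+i\rho^{-1}\sin f\big)e^{-2i\vartheta}.
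\]
We will use $\gamma(1-v)=\rho$ and $\gamma(1+v)=1/\rho$. In this subsection $t=t_n$ and $x=vt_n+\ell X$. For a scalar $q$ write $\q=\left(\begin{smallmatrix}0&-\bar q\\q&0\end{smallmatrix}\right)$.

\begin{lemma}\label{l:model}
Suppose that $\ell^2\h$ is bounded in $L^1_\loc(dX)$. Then, along a subsequence, $q_n\wto\beta e^{-iX^2}$ in $L^2_\loc$, where $\beta$ is a constant with $|\beta|^2=2\kappa(v)$.
\end{lemma}

\begin{proof}
We may assume that $q_n\wto q$. Set $z=\rho(1+\sqrt{2\gamma/t_n}\,\zeta)$. By Taylor's formula, $\theta-\vartheta\to X\zeta+\zeta^2/2$ locally uniformly. The matrix $e^{i\vartheta\sigma_3}\Psi$ solves an equation in $X$ with coefficient
\[
-i\ell\big(k(z)-k(\rho)\big)\sigma_3+\ell e^{i\vartheta\sigma_3}Ue^{-i\vartheta\sigma_3}.
\]
The diagonal of $\ell U$ tends to zero in $L^1_\loc$. So, along a subsequence, $e^{i\vartheta\sigma_3}\Psi$ converges to
\[
\Psi_\infty(X,\zeta)=M(X,\zeta)e^{-i(X\zeta+\zeta^2/2)\sigma_3},\qquad\partial_X\Psi_\infty=(-i\zeta\sigma_3+\q)\Psi_\infty .
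\]
The columns of $M$ are holomorphic in $\zeta\in\C^+$ and have norm at most $1$, and $\det M=a(\rho)$.

For real $\zeta$, \eqref{jump} says that $\psi^-=b\psi^++a\widetilde{\psi^+}$, and this relation is invariant under $SU(2)$. Since $a\to a(\rho)$ and $b\to b(\rho)$ in $L^1_\loc(d\zeta)$, the columns of $\Psi_\infty$ satisfy it with these constants. Taking the determinant with the second column shows that this column has norm $1$. Hence, for almost every real $\zeta$, both columns are unit vectors and $\Psi_\infty^*\Psi_\infty$ is a fixed matrix, independent of $X$. The function
\[
G=\Psi_\infty(X,\zeta)\Psi_\infty(0,\zeta+X)^{-1}=M(X,\zeta)e^{iX^2\sigma_3/2}M(0,\zeta+X)^{-1}
\]
is therefore bounded, with determinant $1$ and unitary boundary values. So $G=G(X)\in SU(2)$, and $G(0)=I$.

Put $\Psi_*=\Psi_\infty(0,\cdot)$. The equation in $X$ becomes
\[
(\Psi_*'\Psi_*^{-1})(\eta)=G^{-1}\big(-i(\eta-X)\sigma_3+\q\big)G-G^{-1}G' ,
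\]
and the left side does not depend on $X$. The coefficient of $\eta$ shows that $G^{-1}\sigma_3G=\sigma_3$, so $G=e^{ig(X)\sigma_3}$. The remaining term shows that $c=X-g'$ and $\beta=qe^{2ig}$ are constants.

Let $n^-,n^+$ be the columns of $M(0,\zeta)$. They satisfy
\begin{align*}
(n_1^-)'&=icn_1^--\bar\beta n_2^-,&(n_2^-)'&=(2i\zeta-ic)n_2^-+\beta n_1^-,\\
(n_1^+)'&=(ic-2i\zeta)n_1^+-\bar\beta n_2^+,&(n_2^+)'&=-icn_2^++\beta n_1^+ .
\end{align*}
Let $\zeta\to\infty$ in a sector $\delta\le\arg\zeta\le\pi-\delta$. By Cauchy's estimates $(n^\pm)'=O(|\zeta|^{-1})$. So $n_2^-$ and $n_1^+$ are $O(|\zeta|^{-1})$, and $n_1^-n_2^+\to a(\rho)\ne0$. The first equation then forces $c=0$. Hence $q=\beta e^{-iX^2}$.

Put $\varkappa=|\beta|^2/2$. Since $(n_2^-)'=O(|\zeta|^{-2})$ in sectors, we have $(n_1^-)'=-i\varkappa n_1^-/\zeta+O(|\zeta|^{-3})$. So $\zeta^{i\varkappa}n_1^-$ has a nontangential limit $C^-$ at infinity. Likewise $\zeta^{-i\varkappa}n_2^+\to C^+$, and $a(\rho)=C^-C^+$. For $\zeta=s+iy$ with $s<0$, the equations give
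\[
\partial_y|n^-|^2\ge4|s||n_2^-|^2-4|\beta||n_2^-|\ge-|\beta|^2/|s| .
\]
Hence $1-|\beta|^2y/|s|\le|n^-|^2\le1$. Let $|\zeta|\to\infty$ and then $\arg\zeta\to\pi$. This gives $|C^-|=e^{-\pi\varkappa}$. The same argument for $n^+$ and $s>0$ gives $|C^+|=1$. So $\varkappa=\kappa(v)$.
\end{proof}

\subsection{The amplitude}

\begin{proposition}\label{p:amp}
There are a function $L(t)\to\infty$ and phases $\Phi_t$, constant on the intervals $L(t)t^{-1/2}[j,j+1)$, such that for every bounded continuous $\chi$
\[
\lim_{t\to\infty}\int\chi(x/t)\,\mathbf f\cdot\cR\,dx=\lim_{t\to\infty}\int\chi(x/t)|\cR|^2dx=\int\chi\gamma^2\A^2dv .
\]
\end{proposition}

\begin{proof}
For $|v|<1$ define
\[
u_t(v)=\gamma^{-2}\sqrt t\,e^{-i\tau}\big(\sin f+iv\gamma f_x-i\gamma f_t\big)\big|_{x=vt},
\]
and extend it by zero. Then $\|\gamma u_t\|_2^2\le4E$.

In the situation of Lemma \ref{l:model} we have $\tau=2\vartheta-X^2+o(1)$ and
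\[
\sin f+iv\gamma f_x-i\gamma f_t=-i\gamma(w+i\rho^{-1}\sin f)+i\rho^{-1}\big(f_x-2ik(\rho)\sin f\big).
\]
Moreover
\[
\ell e^{-2i\vartheta}\big(f_x-2ik(\rho)\sin f\big)=\partial_X(e^{-2i\vartheta}\sin f)+\ell e^{-2i\vartheta}(1-\cos f)f_x\wto0 ,
\]
because $1-\cos f\to0$ locally uniformly in $X$, by \eqref{sob}. So $u_{t_n}(v+\ell X/t_n)$ converges weakly in $L^2_\loc$ to the constant $-4i\sqrt{\gamma/2}\,\beta$, whose modulus is $\A(v)$.

Let $\mathbb E_{t,L}$ denote averaging over the intervals $Lt^{-1/2}[j,j+1)$. We claim that $|\mathbb E_{t,L}u_t|\to\A$ in measure on $(-1,1)$ for each fixed $L$. Otherwise there are $\eps>0$ and $t_n\to\infty$ for which the difference exceeds $\eps$ on sets of measure at least $\eps$. The function $v\mapsto t_n\h(vt_n,t_n)$ has integral $E$. So its Hardy--Littlewood maximal function is at most $CE/\eps$ on subsets of these sets of measure $\eps/2$. Some regular $v$ belongs to infinitely many of the subsets. Along that subsequence the hypothesis of Lemma \ref{l:model} holds at $v$. The averaging interval containing $v$ corresponds to an $X$-interval of fixed length with bounded endpoints. So the modulus of the average tends to $\A(v)$ along a further subsequence, a contradiction.

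Choose a step function $L(t)\le t^{1/4}$ that tends to infinity so slowly that $|\mathbb E_{t,L(t)}u_t|\to\A$ in measure. Let $\Phi_t=\arg\mathbb E_{t,L(t)}u_t$. Then
\[
\int\chi(x/t)\,\mathbf f\cdot\cR\,dx=\Re\int\chi\gamma^2\A\,e^{-i\Phi_t}u_t\,dv .
\]
For $g\in C_c(-1,1)$, the $L^2$ bound on $u_t$ gives
\[
\int ge^{-i\Phi_t}u_t\,dv=\int g|\mathbb E_{t,L(t)}u_t|\,dv+o(1)\to\int g\A\,dv .
\]
Since $\gamma\A\in L^2$, we can approximate $\chi\gamma\A$ in $L^2$ by functions $g/\gamma$. This gives the first limit.

Finally, $t|\cR|^2=\gamma^2\A^2\big(1-v^2\cos2(\tau+\Phi_t)\big)$. Away from $v=0,\pm1$, the integral of $e^{2i\tau}$ in $v$ over any part of an averaging interval is $O(1/t)$. So $\cos2(\tau+\Phi_t)\to0$ weak-$*$, which gives the second limit.
\end{proof}

\subsection{The phase}

\begin{proposition}\label{p:phase}
These phases satisfy statement (4) of Theorem \ref{t:main}.
\end{proposition}

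\begin{proof}
Write $\mathsf s=\sin f$ and $\mathsf c=1-\cos f$.

\emph{Step 1: strong convergence on most windows.} Let $\mathcal D_t(v)=t(|\mathbf f-\cR|^2+\mathsf c^2)(vt,t)$. By Corollary \ref{c:dist} and Proposition \ref{p:amp}, $\mathcal D_t\,dv$ converges weakly to a measure that is singular with respect to $dv$. So for each $\eps>0$ there is a compact set in $(-1,1)$, of measure at least $2-\eps$, with a neighborhood over which $\int\mathcal D_t\,dv<\eps^2$ for large $t$. Fix $R$. By Fubini's theorem and Chebyshev's inequality, the average of $\mathcal D_t(v')$ over $|v'-v|<R/\sqrt t$ tends to zero in measure as a function of $v$. So does its further average over the times in $[t,\lambda t]$. The same is true of $|e^{i\Phi_t(v')}-e^{i\Phi_t(v)}|$, since $L(t)\to\infty$.

Given $t_n\to\infty$, use the variables $t=t_nT$ and $x=vt+\ell X$. Then $\tau=2\vartheta-X^2/T+o(1)$. After passing to a subsequence, for almost every $v$ we have
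\begin{equation}\label{strong}
\ell\mathbf f-\frac4\gamma\sqrt{\frac{2\kappa}T}\Re\Big[e^{i(2\vartheta-X^2/T+\Phi_t(v))}(1,-iv\gamma,i\gamma)\Big]\to0,\qquad\ell\mathsf c\to0 .
\end{equation}
This holds in $L^2([-R,R]\times[1,\lambda])$, and in $L^2(-R,R)$ on the slices $T=1$ and $T=\lambda$, for every $R$.

Fix such a $v\ne0$ with $\kappa>0$. Pass to any further subsequence along which $ie^{i\Phi_t(v)}$ converges weak-$*$ on $(1,\lambda)$ to a function $p(T)$, and converges at $T=1$ and $T=\lambda$ to numbers $p_1$ and $p_\lambda$. It suffices to show that $p_\lambda=\lambda^{-i\kappa}p_1$. Put $\tilde J=e^{i\vartheta\sigma_3}Je^{-i\vartheta\sigma_3}$. Since $\partial_X\vartheta=\ell k(\rho)\to\pm\infty$, \eqref{strong} gives
\begin{equation}\label{weaklim}
q_n\wto q:=\sqrt{\frac{2\kappa}T}\,e^{-iX^2/T}p(T),\qquad\ell\mathsf s\tilde J\wto\frac{2i}\gamma\sigma_3\q,\qquad\ell^2\mathsf c\wto\frac{8\kappa}{\gamma^2T}.
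\end{equation}
The last limit uses $2\mathsf c=\mathsf s^2+\mathsf c^2$, and $\ell^2\mathsf c$ is locally equi-integrable. The first limit also holds on the two slices, with $p_1$ and $p_\lambda$ in place of $p$.

\emph{Step 2: the limit of the Lax pair.} Let $\phi_n=e^{i\vartheta\sigma_3}\T(x,t;\rho)\in SU(2)$. From \eqref{lax},
\[
\partial_+\phi_n=\tfrac12w\tilde J\phi_n,\qquad\rho^2\partial_-\phi_n=\big(\tfrac{i\rho}2\mathsf c\sigma_3+\tfrac12\mathsf s\,\partial_+\tilde J\big)\phi_n .
\]
Put $P=\frac12\mathsf s\tilde J+\frac14\mathsf c$. Using $\partial_+\mathsf s=(1-\mathsf c)w$, $\partial_+\mathsf c=\mathsf sw$ and $\tilde J^2=-I$, we find
\[
(\partial_++\rho^2\partial_-)\phi_n=\partial_+(P\phi_n)+\mathsf c\big(\tfrac38w\tilde J+\tfrac{i\rho}2\sigma_3\big)\phi_n .
\]
By smooth approximation this holds in the sense of distributions for every finite-energy solution. In the new variables it reads
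\begin{equation}\label{timeeq}
\partial_T\Big[\Big(4-\frac{2P}{\gamma\rho}\Big)\phi_n\Big]=\gamma\,\partial_X(\ell P\phi_n)+\gamma^2\ell^2\mathsf c\Big(\frac{3w}{8\rho}\tilde J+\frac i2\sigma_3\Big)\phi_n .
\end{equation}
By \eqref{strong}, $\ell P$ and $\partial_X\phi_n$ are bounded in $L^2_\loc$, both in space-time and on the two slices, and $\ell^2\mathsf cw\to0$ in $L^1_\loc$. So the bracket in \eqref{timeeq}, tested against a function of $X$, is equicontinuous in $T$. Together with the bound on $\partial_X\phi_n$, this shows that a subsequence of $\phi_n$ converges in $L^2_\loc$, in space-time and on the two slices. The limit $\phi$ takes values in $SU(2)$ and is weakly continuous in $T$. By \eqref{weaklim} and $\q^2=-|q|^2I$,
\[
\phi_X=\q\phi,\qquad4\phi_T=i\sigma_3(\q_X+gI)\phi,\qquad g=\frac{4\kappa}T-|q|^2=\frac{2\kappa}T(2-|p|^2).
\]

These equations show that $\phi$ and $\phi_X$ are Lipschitz in $T$. Since $\q=\phi_X\phi^{-1}$, the function $p$ is Lipschitz, with $p(1)=p_1$ and $p(\lambda)=p_\lambda$. The compatibility condition is $4q_T=-iq_{XX}-2igq$. Inserting \eqref{weaklim} gives
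\[
p'=-\frac{i\kappa}T(2-|p|^2)p .
\]
So $|p|=|p_1|=1$ for all $T$, and $p_\lambda=\lambda^{-i\kappa}p_1$.
\end{proof}

\section{Soliton resolution}\label{s:res}

\begin{proof}[Proof of Theorem \ref{t:main}]
Statement (4) is Proposition \ref{p:phase}. We first prove (1)--(3) along a subsequence of an arbitrary sequence $t_n\to\infty$.

\emph{Step 1: extraction.} Suppose that sequences $x_n^1,\dots,x_n^K$ have been chosen. Let $\delta_K$ be the supremum of $\limsup_n\int_{|x-y_n|<1}\h(x,t_n)\,dx$ over all sequences with $|y_n-x_n^j|\to\infty$ for $j\le K$. If $\delta_K=0$, stop. Otherwise choose such a sequence $x_n^{K+1}$, and a subsequence along which the integral has a limit of at least $\delta_K/2$ and Proposition \ref{p:rigid} applies. Since $\sum\delta_K\le2E$, we have $\delta_K\to0$.

Along a diagonal subsequence, $\vec f(\cdot+x_n^j,t_n)$ converges locally strongly to a nonzero bound state $\vec W^j$ of velocity $\lim x_n^j/t_n$. Its eigenvalues are eigenvalues of $f$, since $a_{W^j}$ divides $a$. For fixed $K$ let $G_{n,R}=\{y:|y-x_n^j|\ge R\text{ for all }j\le K\}$. By the definition of $\delta_K$,
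\begin{equation}\label{gap}
\lim_{R\to\infty}\limsup_n\sup_{y\in G_{n,R}}\int_{|x-y|<1}\h(x,t_n)\,dx\le\delta_K .
\end{equation}

\emph{Step 2: no eigenvalue is lost.} Let $z$ be an eigenvalue. Let $\Gamma$ bound a small closed disc about $z$ that contains no other eigenvalue. On $\Gamma$ we have $|m^-|\ge|a|\ge c>0$. Take $K$, then $R$, then $n$ large. By Lemma \ref{l:jost}(2) and \eqref{gap}, $|m_2^-(x,t_n,\cdot)|<c/2$ on $\Gamma$ for all $x\in G_{n,2R}$. So $m_1^-$ does not vanish on $\Gamma$, and its number of zeros inside $\Gamma$ is constant on each component of $G_{n,2R}$. By Lemma \ref{l:jost}(2), this number is $0$ on the leftmost component and $\ord_za$ on the rightmost one.

At $x_n^j\pm2R$ the function $m_1^-$ converges to $\alpha^-m^-_{W^j,1}(\pm2R,\cdot)$, where $\alpha^-$ depends on $j$. For large $R$ these two limits are close on $\Gamma$ to $\alpha^-a_{W^j}$ and $\alpha^-$. So the number of zeros increases by $\ord_za_{W^j}$ across $x_n^j$. For all large $K$ we conclude that
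\[
\sum_{j\le K}\ord_za_{W^j}=\ord_za .
\]
Each term is $0$ or $1$. By \eqref{trace} it also follows that $\sum_jE(\vec W^j)=E_\sol$. The center of $z$ in $\vec W^j(\cdot-x_n^j)$ is $x_n^j+O(1)=v(z)t_n+o(t_n)$.

\emph{Step 3: the remainder.} Let $\vec r_n=\vec f(t_n)-\sum_{j\le K}\vec W^j(\cdot-x_n^j)$. Modulo $2\pi$, it tends to zero in $H^1\times L^2$ on each interval $|x-x_n^j|<R$. On $G_{n,R}$ the sum is, modulo $2\pi$, as small as we wish in $H^1\times L^2$ when $R$ is large. Therefore
\begin{gather*}
\limsup_n\sup_y\int_{|x-y|<1}\h(\vec r_n)\le\delta_K,\qquad E(\vec r_n)\to E-\sum_{j\le K}E(\vec W^j),\\
\Big\|\mathbf f(t_n)-\sum_{j\le K}\mathbf W^j(\cdot-x_n^j)-\mathbf r_n\Big\|_2\to0 .
\end{gather*}
The function $r_n$ is continuous and $r_n(-\infty)=0$. So \eqref{sob} gives $\limsup\|r_n\|_\infty\lesssim\delta_K^{1/2}$ when $\delta_K$ is small. This bounds the quantity in (2).

In the limit $n\to\infty$, it also gives $\|r_n-\sin r_n\|_2=O(\delta_K)$ and $\|\mathbf r_n\|_2^2=2E(\vec r_n)+O(\delta_K)$. Since $|\cR|\lesssim t^{-1/2}(\gamma\A)(x/t)$, the inner product of $\cR$ with each $\mathbf W^j(\cdot-x_n^j)$ tends to zero. By Proposition \ref{p:amp}, both $\int\mathbf r_n\cdot\cR$ and $\|\cR\|_2^2$ tend to $2E_\rad$. Expanding the square, we see that the quantity in (3) is, for large $n$,
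\[
(E-E_\sol)-2E_\rad+E_\rad=E_\sing
\]
up to an error $O(\delta_K)+\sum_{j>K}E(\vec W^j)+o(1)$. By Lemma \ref{l:multi}, we may replace each $\vec W^j$ by a finite truncation with the same norming constants, at an arbitrarily small cost in $H^1\times L^2$.

\emph{Step 4: all times.} Call a finite family of finite bound states \emph{$N$-good} at time $t$ if:
\begin{itemize}
\item it uses only eigenvalues of $f$, none more often than its multiplicity;
\item it uses each of the first $N$ eigenvalues $z$ exactly that often, with centers within $t/N$ of $v(z)t$ and at least $N$ apart;
\item the quantities in (2) and (3) are within $1/N$ of their claimed limits.
\end{itemize}
By Steps 1--3, every sequence $t_n\to\infty$ has a subsequence along which $N$-good families exist. So they exist for all large $t$. Choosing an $N(t)$-good family, with $N(t)\to\infty$ slowly, completes the proof.
\end{proof}

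\begin{proof}[Proof of Theorem \ref{t:exact}]
Let $t_n\to\infty$ and $x_n=v(\rho)t_n$, and apply Proposition \ref{p:rigid}. For $z\in Z_\rho$ we have $|e^{2i\theta_n(z)}|=1$, so we may assume that $e^{2i\theta_n(z)}\to\omega(z)$. By \eqref{norming}, $\alpha^-m_W^-=c\,\omega\,\alpha^+m_W^+$ at $z$. Since $z$ is a simple zero of $a$, neither of $\alpha^\pm(z)$ vanishes.

There is no atom at $\pm\rho$, so $\nu_{\alpha^\pm}$ give no mass to $|z|=\rho$. Proposition \ref{p:rigid}(1) then yields $\alpha^-=a_>$, $\alpha^+=a_<$ and $a_W=B_{Z_\rho}$. Hence $\vec W=\vec W[Z_\rho,c\,\omega\,a_</a_>]$. By \eqref{norming} and Lemma \ref{l:multi}, $\vec W_\rho(\cdot+x_n,t_n)$ converges to the same state in the energy space. This proves the first assertion.

Under the last hypothesis, these finitely many limits contain all the eigenvalues. By Step 2 above, they are all the profiles $\vec W^j$, up to translation. Step 3 then applies with $\delta_K=0$.
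\end{proof}

\section{The singular part and asymptotic stability}\label{s:stab}

\subsection{The singular part}

\begin{proof}[Proof of Theorem \ref{t:sing}]
If $\h$ has compact support, then $a$ extends holomorphically to $\C\setminus\{0\}$, so $E_\sing=0$. Such states are dense.

Let $\vec f_n\to\vec f$ in the energy space. Lemma \ref{l:weak} gives $E(\vec f)+\|\nu_{\alpha^-}\|+\|\nu_{\alpha^+}\|\le E(\vec f)$, so $\alpha^\pm=1$. The boundary values of $m_n^\pm$ are unit vectors that converge weakly to unit vectors, so they converge in $L^2_\loc$. Hence $a_n\to a$ locally in measure on $\R$. By Fatou's lemma and Hurwitz's theorem, $E_\rad$ and $E_\sol$ are lower semicontinuous. So $E_\sing$ is upper semicontinuous, and its zero set is a $G_\delta$.

For the example, let $Z_N=\{e^{ij/N^2},-e^{-ij/N^2}:1\le j\le N\}$. The states $\vec W[Z_N,1]$ have energy at most $16$, and
\[
B_{Z_N}\to S:=\exp\Big(-\frac i{z-1}-\frac i{z+1}\Big).
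\]
Let $\Pi$ be the orthogonal projection onto the span of $(1,-1)^T$. The matrix $I+(B_{Z_N}-1)\Pi$ has the three properties listed in the proof of Lemma \ref{l:multi}, with $x=0$. So it equals $(m^-,m^+)(0,\cdot)$, and $m_2^-(0,\cdot)\to(1-S)/2\not\equiv0$. The weak limit $\vec W$ given by Lemma \ref{l:weak} is therefore not zero. Its function $a_W$ divides $S$ and is symmetric, so it has the stated form, with $\sigma>0$ by \eqref{trace}. The remaining claims follow from Theorem \ref{t:main}(2) and Corollary \ref{c:dist}.
\end{proof}

\subsection{Asymptotic stability and its failure at the endpoint}

\begin{proof}[Proof of Corollary \ref{c:stab}]
(1) Since $L^{2,s}\subset L^1$, Lemma \ref{l:jost}(4) shows that $a-a_W$ is uniformly small for $|z|\ge1$. By \eqref{sym} it is also small for $|z|\le1$. Rouch\'e's theorem gives the claim about the eigenvalues. Near the real axis $|a|\ge\frac12$, so $\mu$ is absolutely continuous. Now apply Theorem \ref{t:exact}.

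(2) Fix $0\le\chi\in C_c^\infty(1,2)$ with integral $1$, and put
\[
g=\frac{3\pi}N\sum_{j=1}^N2^{-j}\chi(2^{-j}\cdot),\qquad g_L=L^{-1}g(\cdot/L).
\]
The summands have disjoint supports, so $\|g_L\|_{H^{n,1/2}}\le C_nN^{-1/2}$ for all $L\ge1$. Fix $N$ so that this is less than $\eps$.

For the state $(0,g)$ we have $A=-ik\sigma_3+\frac g4J$, so its function $a$ is a function $\mathsf a(k)$ of $k$ alone. For $k=i\eta$ the Jost solution $\psi^-$ is real. Its polar angle $\varphi$ starts at $0$ and satisfies $\varphi'=\frac g4-\eta\sin2\varphi$. At the right end of the support of $g$, the angle equals $3\pi/4$ if $\eta=0$, and it is less than $\pi/4$ if $\eta$ is large. So it equals $\pi/2$ for some $\eta>0$, and then $\mathsf a(i\eta)=0$. For the state $(0,g_L)$ the corresponding function is $\mathsf a(Lk)$.

Now consider $\vec W+(0,g_L)$. Let $\xi$ range over a small disc about $i\eta$, and let $z$ be the solution of $k(z)=\xi/L$ near $1$. We compute $a=\det(m^-,m^+)$ at $x=L$, which lies to the left of the support of $g_L$, and let $L\to\infty$. The norm $\|U_W\|_{L^1(L,\infty)}$ tends to zero.

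By Lemma \ref{l:jost}(4), $m^+(L)$ differs by $o(1)$ from the Jost function of $(0,g_L)$. By \eqref{volt}, $m_1^-(L)\to a_W(1)$. Since $|a_W(1)|=1$ and $|m^-|\le1$, we get $m^-(L)\to a_W(1)\e_1$. Hence $a(z)\to a_W(1)\mathsf a(\xi)$ uniformly in $\xi$. By Hurwitz's theorem, for large $L$ the function $a$ has a zero in $\C^+$ within $O(1/L)$ of $1$. By Theorem \ref{t:main}(1), the corresponding breather is present for all large times.
\end{proof}

\end{document}
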